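\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
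\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Level raising for torsion classes and $K_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A non-Eisenstein system of Hecke eigenvalues in the mod $p$ cohomology of an arithmetic group is expected to have a generic constituent at each prime away from $p$. We prove this at split, unramified primes of norm $1$ modulo $p$, for every absolutely almost simple group over every number field and all large $p$, under a regularity condition that is empty for totally real fields. For arbitrary systems, including Eisenstein ones, we reach the same conclusion whenever a reduction map on $K_3$ vanishes.
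\end{abstract}

\section{Introduction}

\subsection{Overview}

Let $G$ be an absolutely almost simple group over a number field $F$ with integer ring $\OO$, and let $\theta$ be a system of Hecke eigenvalues in the mod $p$ cohomology of a locally symmetric space $Y_K$ for $G$. For a prime $\fq \nmid p$ not dividing the level, this article relates
\begin{itemize}
\item the action of the finite group $G(\F_{\fq})$ on the $\theta$-part of the cohomology of the principal congruence cover $Y_{K(\fq)}$, and
\item the reduction map $K_3(\OO;\Z/p) \to K_3(\F_{\fq};\Z/p)$.
\end{itemize}

A cuspidal automorphic representation of $\GL_n$ is generic at every place. Compatibility with the local correspondence of Emerton and Helm \cite{eh} predicts the same of mod $p$ cohomology: a non-Eisenstein $\theta$ should be accompanied by a generic representation at $\fq$. When the principal series attached to $\theta$ is reducible modulo $p$, this is a statement about level raising. It says that the spherical constituent, which is visible at level $K$, does not occur without the generic one. Suppose that $G$ is split at $\fq$ and that $\Nm\fq \equiv 1 \bmod p$, as in the work of Clozel, Harris and Taylor \cite{cht}. The only generic simple module in the principal block of $G(\F_{\fq})$ is then the Steinberg module, and the problem reads as follows.

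\begin{question} \label{mainq}
Is the Steinberg module of $G(\F_{\fq})$ a Jordan--H\"older constituent of the $\theta$-part of the cohomology of $Y_{K(\fq)}$?
\end{question}

The answer is yes if $\theta$ lifts to a generic cusp form, and also if the $\theta$-part lies in a single degree, since it is then projective. Neither argument applies to torsion classes spread over many degrees. The finer statement known as Ihara's lemma holds for modular curves \cite{ihara, ribet} and Shimura curves \cite{dt, ms}, and it was conjectured for definite unitary groups in \cite{cht}. Calegari and Venkatesh \cite{cv} proved it, and with it level raising for torsion, for the first homology of arithmetic $3$-manifolds, given the congruence subgroup property for the associated $S$-arithmetic groups. We know of no earlier result on Question \ref{mainq} that applies to torsion in arbitrary degree over an arbitrary number field, where Galois representations are not available.

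We give a positive answer for all $G$ and $F$ and all $p$ outside an explicit finite set. If $F$ is totally real, nothing is required of $\theta$. In general, we require that $\theta$ have regular Satake parameter at enough primes, a condition which takes the place of being non-Eisenstein. This condition is also unnecessary at those $\fq$ for which the reduction map on $K_3$ is zero, and such primes have positive density.

The appearance of $K_3$ has two precedents. Calegari and Venkatesh \cite{cv} tied this reduction map to Eisenstein classes for $\PGL_2$ over fields with one complex place, and in that case our results for Eisenstein systems overlap with theirs. Venkatesh \cite[\S 5]{venkatesh} used reduction maps in $K$-theory to study the classes on $Y_K$ that are pulled back from $G(\F_{\fq})$. What is new here is that one such class, of degree three, detects the Steinberg module in every rank.

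We do not prove Ihara's lemma. Our method produces a subquotient and does not say in which degree it lies. It also gives nothing when $p$ is prime to the order of $G(\F_{\fq})$.

\subsection{Detailed summary}

\subsubsection{The result}

Suppose that $p > [F:\Q]\dim G + 1$, and allow any mod $p$ coefficient system $L$. Call a prime $\fq$ admissible if it is prime to the level, $G$ is split at $\fq$, and $\Nm\fq \equiv 1 \bmod p$. Reduction at $\fq$ gives a linear form $\lambda_{\fq}$ on $V = K_3(\OO;\Z/p)$. We call $\theta$ nondegenerate if, after discarding any finite set of primes, the dual of $V$ is spanned by the forms $\lambda_{\fl}$ for the admissible $\fl$ at which $\theta$ has regular Satake parameter. The following is Corollary \ref{maincor} in the case of one prime.

\begin{thm}
Let $\fq$ be admissible. The Steinberg module is a constituent of $H^*(Y_{K(\fq)},L)_{\theta}$ if
\begin{enumerate}
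\item[a.] $\lambda_{\fq} = 0$, or
\item[b.] $p \nmid |K_2(\OO)|$ and $\theta$ is nondegenerate.
\end{enumerate}
\end{thm}

If $F$ is totally real and $p \nmid |K_2(\OO)|$, then $V = 0$, so the theorem applies to every $\theta$ and every admissible $\fq$. For an inner form of a split group, $\theta$ is nondegenerate as soon as it is regular at a proportion greater than $1/p$ of the admissible primes (Lemma \ref{nondegcrit}). The condition $\lambda_{\fq} = 0$ means that some extension of $\mu_p$ by $\Z/p$ is split at $p$ and ramified exactly at $\fq$. Part a therefore attaches generic Eisenstein classes to such Galois modules over any number field (Corollary \ref{eiscor}).

\subsubsection{The class of degree three}

Set $Q = G(\F_{\fq})$. There is a class $e \in H^3(Q,\F_p)$ whose restriction to a split torus is given by the Killing form. Cup product with $e$ makes the cohomology of the torus into a Koszul complex, whose only cohomology is the sign character of the Weyl group. It follows that cup product with $e$ is exact on $H^*(Q,\sigma)$ for each simple module $\sigma$ other than the Steinberg module.

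To pass from simple modules to complexes, we view $e$ as an extension and take its $(p-1)$st symmetric power $\mc{S}$. This is an iterated extension of trivial modules in which every connecting map between adjacent terms is $e$. After tensoring with a complex $\mc{K}$ that kills the polynomial part of $H^*(Q,\F_p)$, we find that $M \otimes \mc{K} \otimes \mc{S}$ has a long gap in its $Q$-cohomology whenever $M$ has no Steinberg constituent. If $e$ vanishes on $Y_K$, then $\mc{S}$ splits there, and the cohomology of $Y_K$ is repeated in every second degree. This leaves no room for a gap.

\subsubsection{Auxiliary primes}

Every linear relation among the forms $\lambda_{\fq}$ also holds among the corresponding classes on $Y_K$ (Lemma \ref{reciprocity}). This proves part a. For part b, we write $\lambda_{\fq}$ as a combination of forms $\lambda_{\fl}$ at regular primes. Passing to Iwahori level at these primes, with a choice of refinement, does not change the $\theta$-part of cohomology. At that level, the class attached to $\fl$ lies in the ideal generated by certain Chern classes, so it vanishes on a torus bundle. We run the argument on that bundle.

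\section{Background}

This section fixes notation and recalls what we need about arithmetic groups, $K_3$, and Iwahori--Hecke algebras.

\subsection{Cohomology of arithmetic groups}

\begin{notation}
Let $F$ be a number field with integer ring $\OO$, finite adeles $\Af$, and $r_2$ complex places. Let $G$ be a connected, absolutely almost simple $F$-group of dimension $g$ and absolute rank $r$. Let $X$, $X_*$, $\Phi$, and $W$ be the character lattice, cocharacter lattice, roots, and Weyl group of its split form, and set $N = |\Phi|/2$, so that $g = r+2N$. Let $d$ be the dimension of the symmetric space of $G(F \otimes \R)$. Let $p$ be a prime, and set $k = \overline{\F}_p$. Tensor products of $k$-modules are taken over $k$.
\end{notation}

The following is in force throughout.

\begin{hypothesis} \label{phyp}
We have $p > [F:\Q]g+1$.
\end{hypothesis}

\begin{lemma} \label{numerics} \
\begin{enumerate}
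\item[a.] The group $G(F)$ has no element of order $p$.
\item[b.] The order of $W$ is prime to $p$, and $\sum_{\alpha \in \Phi} \alpha \otimes \alpha$ is a nondegenerate form on $X_*/pX_*$.
\item[c.] We have $g + d + rr_2 + 4 < 2p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of $\Ad \colon G(F) \to \GL_{[F:\Q]g}(\Q)$ has order at most $r+1$, and the target has no element of order $p$. This gives a.

Note that $p \ge 5$ and that $p$ exceeds $r+1$, the Coxeter number, and the dual Coxeter number $h^{\vee}$. In particular, $p \nmid |W|$. On the simple coroots, the form in b has as its Gram matrix the product of $2h^{\vee}$, the Cartan matrix, and a diagonal matrix with entries in $\{1,2,3\}$. The determinant of the Cartan matrix is at most $r+1$, and the index of the coroot lattice in $X_*$ divides it. This gives b.

A real place contributes at most $r+N$ to $d + rr_2$, and a complex place contributes $g + r = 2(r+N)$. So $d + rr_2 \le [F:\Q](g-1)$, and c follows.
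\end{proof}

\begin{definition}
Let $K = \prod_v K_v$ be a compact open subgroup of $G(\Af)$, and let $L$ be a finite-dimensional smooth $k$-representation of $K$. Let $C^{\infty}$ be the space of functions $G(\Af) \to k$ that are right-invariant under some open subgroup. We set
$$
\mc{A}(K,L) = (C^{\infty} \otimes L)^K \quad \text{and} \quad H^i(Y_K,L) = H^i(G(F),\mc{A}(K,L)),
$$
where $K$ acts on $C^{\infty}$ by right translation and $G(F)$ by left translation.
\end{definition}

\begin{remark} \label{shapiro}
For $h \in G(\Af)$, the group $\Gamma_h = G(F) \cap hKh^{-1}$ maps to $K$ by $\gamma \mapsto h^{-1}\gamma h$. Shapiro's lemma gives
$$
H^i(Y_K,L) \cong \bigoplus_h H^i(\Gamma_h,L),
$$
with $h$ running over representatives of the finite set $G(F) \backslash G(\Af)/K$. By Lemma \ref{numerics}a, this is the usual cohomology of the locally symmetric space. It is finite-dimensional and vanishes for $i > d$ \cite{bs}. If $K'$ is open and normal in $K$, then $K/K'$ acts freely on $G(\Af)/K'$, so $\mc{A}(K',L)$ is a coinduced $K/K'$-module.
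\end{remark}

Fix $K$ and $L$. Let $S$ be a finite set of primes containing those over $p$ and such that, for $v \notin S$, the group $K_v$ is hyperspecial and acts trivially on $L$. For such $v$, write $K_v = \mc{G}_v(\OO_v)$ with $\mc{G}_v$ a semisimple model, almost all of these coming from one global model.

\begin{definition} \
\begin{enumerate}
\item[a.] For $v \notin S$, let $\mc{H}_v$ be the spherical Hecke algebra over $k$. For any prime $v$, let $\mf{Z}_v$ be the center of the category of smooth $k$-representations of $G(F_v)$. Set
$$
\T_S = \bigotimes_{v \in S} \mf{Z}_v \otimes \bigotimes_{v \notin S} \mc{H}_v.
$$
\item[b.] Given a character $\theta$ of a commutative $k$-algebra and a finite-dimensional module $M$ for that algebra, we write $M_{\theta}$ for the generalized eigenspace.
\item[c.] An \emph{eigensystem} is a character $\theta \colon \T_S \to k$ with $H^*(Y_K,L)_{\theta} \neq 0$.
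\item[d.] For $\fq \notin S$, set $Q_{\fq} = \mc{G}_{\fq}(\F_{\fq})$, and let $K(\fq)$ be the kernel of $K \to Q_{\fq}$. We call $\fq$ \emph{admissible} if $G$ is split over $F_{\fq}$ and $\Nm\fq \equiv 1 \bmod p$.
\end{enumerate}
\end{definition}

The commutative algebra $\T_S$ acts on the $G(F)$-module $\mc{A}(K,L)$. The action of $\mf{Z}_v$ on $K_v$-invariants factors through a homomorphism $\mf{Z}_v \to \mc{H}_v$, so an eigensystem gives a character of $\T_{S'}$ for each finite $S' \supset S$, which we also denote by $\theta$. In particular, $H^*(Y_{K(\fq)},L)_{\theta}$ is defined using $\T_{S \cup \{\fq\}}$, and it is a $k[Q_{\fq}]$-module. We include the factors $\mf{Z}_v$ only to keep track of the eigenvalues at $\fq$.

\subsection{Reduction maps on $K_3$}

For a finite cyclic group $C$ of order divisible by $p$, we have $H^*(C,\F_p) = \bigwedge[s] \otimes \F_p[y]$ with $s$ of degree $1$ and $y$ of degree $2$. The class $y$ is that of an abelian extension of $C$ by $\F_p$. The following is proven in \cite[\S 8]{quillen}.

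\begin{theorem}[Quillen] \label{quillen}
Let $q$ be a prime power prime to $p$, set $C = \F_q(\mu_p)^{\times}$, and let $m$ be the integer part of $n/[\F_q(\mu_p):\F_q]$. Restriction to the block diagonal subgroup $C^m$ identifies $H^*(\GL_n(\F_q),\F_p)$ with the invariants in $H^*(C^m,\F_p)$ of $\Gal(\F_q(\mu_p)/\F_q)^m \rtimes S_m$.
\end{theorem}

If $q \equiv \pm 1 \bmod p$, then $\sum_{i=1}^m s_iy_i$ is invariant. The corresponding classes are compatible as $n$ grows, so they define a class in $H^3(\GL(\F_q),\F_p)$. It is nonzero on $\SL_2(\F_q)$, as one sees by restricting to a torus of order divisible by $p$.

\begin{definition} \label{classes}
Set $V = H_3(\SL(\OO),\F_p)$. Let $\fq \notin S$ satisfy $\Nm\fq \equiv \pm 1 \bmod p$, and let $\epsilon_{\fq} \in H^3(\GL(\F_{\fq}),\F_p)$ be the class just described.
\begin{enumerate}
\item[a.] Let $\lambda_{\fq} \in H^3(\SL(\OO),\F_p) = V^*$ be the pullback of $\epsilon_{\fq}$ by reduction modulo $\fq$.
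\item[b.] Let $e_{\fq} \in H^3(Q_{\fq},\F_p)$ be the pullback of $\epsilon_{\fq}$ by $\Ad \colon Q_{\fq} \to \GL_g(\F_{\fq})$.
\end{enumerate}
\end{definition}

\begin{theorem}[Soul\'e, Levine, Merkurjev-Suslin] \label{Kthree}
There are isomorphisms
$$
V \cong K_3(\OO;\Z/p) \cong H^1(\OO[\tfrac{1}{p}],\mu_p^{\otimes 2})
$$
under which the kernel of $\lambda_{\fq}$ is the kernel of reduction to $K_3(\F_{\fq};\Z/p) \cong H^1(\F_{\fq},\mu_p^{\otimes 2})$. If $p \nmid |K_2(\OO)|$, then $\dim V = r_2$.
\end{theorem}

\begin{proof}
For $A = \OO$ or $\F_{\fq}$, the Hurewicz maps $K_i(A) \to H_i(\SL(A),\Z)$ with $i \in \{2,3\}$ are isomorphisms away from $2$ \cite[\S IV.1]{weibel}. Thus $K_3(A;\Z/p) \cong H_3(\SL(A),\F_p)$. For $A = \F_{\fq}$, this group has order $p$, and $\epsilon_{\fq}$ is nonzero on it. The second isomorphism is the Chern class of \cite{soule}, which is compatible with reduction and is bijective by \cite{levine, mes}. Finally, $K_3(\OO)$ has rank $r_2$, and it has no $p$-torsion since $[F(\mu_p):F] > 2$ \cite[\S VI.5]{weibel}.
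\end{proof}

\begin{remark} \label{chebotarev}
A nonzero $v \in V$ restricts to a nonzero homomorphism on the absolute Galois group of $F(\mu_p)$. This cuts out an extension $F^{(v)}$ of $F(\mu_p)$ of degree $p$ that is Galois over $F$. For admissible $\fq$, we have $\lambda_{\fq}(v) = 0$ if and only if $\fq$ splits completely in $F^{(v)}$. By the Chebotarev density theorem, the admissible $\fq$ with $\lambda_{\fq} = 0$ have positive density.
\end{remark}

\subsection{Iwahori level} \label{iwahori}

Let $\fl$ be admissible. Choose a split maximal torus and a Borel subgroup containing it in $\mc{G}_{\fl}$, and let $I \subset K_{\fl}$ be the resulting Iwahori subgroup. Let $\Delta_{\fl}$ be the maximal $p$-quotient of the $\F_{\fl}$-points of the torus, and let $I_1$ be the kernel of $I \to \Delta_{\fl}$. We use the following standard facts: see \cite{im} and \cite[\S 4]{venkatesh}.

\begin{remark} \label{iwfacts}
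Let $\Pi$ be a smooth $k$-representation of $G(F_{\fl})$.
\begin{enumerate}
\item[a.] Since $\Nm\fl = 1$ in $k$, the Iwahori--Hecke algebra over $k$ is the group algebra $k[X_* \rtimes W]$. We have $\Pi^{K_{\fl}} = (\Pi^I)^W$, and $k[X_*]^W$ acts on this space through the Satake isomorphism $k[X_*]^W \cong \mc{H}_{\fl}$.
\item[b.] Fix a uniformizer $\varpi$. For dominant $\nu \in X_*$, the operators $U_{\fl,\nu} = [I_1\nu(\varpi)I_1]$ on $\Pi^{I_1}$ commute with each other and with $\Delta_{\fl}$, and they are multiplicative in $\nu$. On $\Pi^I$, the operator $U_{\fl,\nu}$ acts as $\nu \in k[X_* \rtimes W]$.
\end{enumerate}
\end{remark}

\begin{definition}
A \emph{Satake parameter} of $\theta$ at $\fl$ is a character $\chi \colon X_* \to k^{\times}$ that induces $\theta|_{\mc{H}_{\fl}}$ on $k[X_*]^W$. We say that $\fl$ is \emph{$\theta$-regular} if it is admissible and $\chi$ has trivial stabilizer in $W$.
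\end{definition}

\begin{lemma} \label{regular}
Let $\fl$ be $\theta$-regular with Satake parameter $\chi$. For a finite-dimensional $k[X_* \rtimes W]$-module $M$, the map $\sum_{w \in W} w$ is an isomorphism from $M_{\chi}$ to the generalized eigenspace of $\theta|_{\mc{H}_{\fl}}$ in $M^W$.
\end{lemma}

\begin{proof}
The generalized eigenspace in $M$ of $k[X_*]^W$ is the direct sum of the spaces $M_{w\chi}$ for $w \in W$, and $W$ permutes these simply transitively.
\end{proof}

\section{Cohomological study} \label{cohstudy}

In this section, $Q$ is any finite group and $e \in H^3(Q,k)$ is any class. We show that the cohomology of a $Q$-cover on whose base $e$ vanishes cannot be built only from modules on which $e$ acts exactly. By a \emph{finite complex}, we mean a bounded complex of finite-dimensional $k[Q]$-modules. Cohomology of a group with coefficients in a complex is hypercohomology.

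\subsection{Symmetric powers of an extension}

\begin{definition}
For $x \in H^n(Q,k)$ with $n \ge 2$, choose a Yoneda extension
$$
0 \to k \to E^0 \to \cdots \to E^{n-1} \to k \to 0
$$
of finite-dimensional modules representing $x$. Let $\mc{E}(x)$ be the finite complex $E^{\bullet}$.
\end{definition}

There are chain maps $\iota \colon k \to \mc{E}(x)$ and $\pi \colon \mc{E}(x) \to k[1-n]$. For any finite complex $A$, they give an exact sequence
\begin{equation} \label{gysin}
\cdots \to H^{i-n}(Q,A) \xrightarrow{\pm x} H^i(Q,A) \to H^i(Q,A \otimes \mc{E}(x)) \to H^{i-n+1}(Q,A) \to \cdots.
\end{equation}

\begin{definition}
Set $\mc{E} = \mc{E}(e)$. For $j < p$, let $\mc{S}^j$ be the image of the idempotent $\frac{1}{j!}\sum_{\tau \in S_j} \tau$ on $\mc{E}^{\otimes j}$, where $S_j$ acts with the usual signs. Set $m = p-1$ and $\mc{S} = \mc{S}^m$.
\end{definition}

We write $\tau_{\le i}$ and $\tau_{\ge i}$ for the canonical truncations of a complex.

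\begin{lemma} \label{sym}
The module $H^i(\mc{S})$ is $k$ for $i \in \{0,2,\ldots,2m\}$ and is zero otherwise. For $1 \le j \le m$, the following hold.
\begin{enumerate}
\item[a.] The complex $\tau_{\ge 2j-2}\tau_{\le 2j}\mc{S}$ is quasi-isomorphic to $\mc{E}[2-2j]$.
\item[b.] If $e$ pulls back to zero under a homomorphism $\Gamma \to Q$, then $\tau_{\le 2j-2}\mc{S} \to \tau_{\le 2j}\mc{S}$ is split injective in the derived category of $k[\Gamma]$-modules.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a$ and $b$ be the generators of $H^0(\mc{E})$ and $H^2(\mc{E})$. Both have even degree, so by the K\"unneth formula, $H^*(\mc{S}^j)$ has as a basis the symmetrized tensors $a^{j-i}b^i$ for $0 \le i \le j$. This gives the first statement.

Inserting $\iota$ in $m-j$ further factors and symmetrizing gives a chain map $\mc{S}^j \to \mc{S}$ that takes $a^{j-i}b^i$ to $a^{m-i}b^i$. It identifies $\mc{S}^j$ with $\tau_{\le 2j}\mc{S}$ in the derived category. The chain map
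$$
1 \otimes \pi^{\otimes (j-1)} \colon \mc{S}^j \to \mc{E}[2-2j]
$$
takes $b^j$ to $b$ and $ab^{j-1}$ to $a/j$. This proves a.

In b, the complex $\mc{E}$ is isomorphic to $k \oplus k[-2]$ in the derived category of $k[\Gamma]$-modules. Then $\mc{E}^{\otimes m}$ is also isomorphic to the sum of its shifted cohomology modules, so the maps between its truncations are split injective. This property passes to the direct summand $\mc{S}$.
\end{proof}

\subsection{Gaps in cohomology}

Fix a finite complex $\mc{K}$ such that $H^0(\mc{K}) = k$, such that $H^i(\mc{K}) = 0$ for $i < 0$, and such that $Q$ acts trivially on $H^*(\mc{K})$.

\begin{definition} \label{negligible}
A simple $k[Q]$-module $\sigma$ is \emph{negligible} if $H^*(Q,\sigma \otimes \mc{K})$ vanishes in degrees greater than $g$ and cup product with $e$ on it has kernel equal to its image.
\end{definition}

\begin{proposition} \label{gap}
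Let $M$ be a finite-dimensional $k[Q]$-module with only negligible constituents. Then $H^i(Q,M \otimes \mc{K} \otimes \mc{S}) = 0$ for $g < i < 2m$.
\end{proposition}

\begin{proof}
By induction on the length, we may suppose that $M$ is simple. Filter $\mc{S}$ by the subcomplexes $\tau_{\le 2j}\mc{S}$. The first page of the resulting spectral sequence has, for $0 \le j \le m$, a copy of $H^*(Q,M \otimes \mc{K})$ with degrees raised by $2j$. By Lemma \ref{sym}a and \eqref{gysin}, the differential from the $j$th copy to the $(j-1)$st is in each degree a nonzero multiple of cup product with $e$. As $M$ is negligible, only the copies with $j = 0$ and $j = m$ contribute to the second page. The former lies in degrees at most $g$, and the latter in degrees at least $2m$.
\end{proof}

\begin{theorem} \label{criterion}
Let $\theta$ be a character of a commutative $k$-algebra $\T$. Let $C$ be a complex of $\T[Q]$-modules in nonnegative degrees whose cohomology is finite-dimensional and vanishes above degree $D$, where $g+D+4 < 2p$. Suppose the following.
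\begin{enumerate}
\item[i.] There are finitely many homomorphisms $\Gamma_h \to Q$ under which $e$ pulls back to zero, $k[\Gamma_h]$-modules $L_h$, and isomorphisms
$$
H^*(Q,C \otimes A) \cong \bigoplus_h H^*(\Gamma_h,L_h \otimes A)
$$
that are natural in the finite complex $A$.
\item[ii.] We have $H^i(Q,C)_{\theta} \neq 0$ for some $i \le D$.
\end{enumerate}
Then $H^*(C)_{\theta}$ has a constituent that is not negligible.
\end{theorem}

\begin{proof}
All cohomology groups below are finite-dimensional $\T$-modules, and $M \mapsto M_{\theta}$ is exact on these. Suppose that each constituent of $H^*(C)_{\theta}$ is negligible. Filtering $C$ by its truncations and applying Proposition \ref{gap}, we obtain
\begin{equation} \label{vanish}
H^i(Q,C \otimes \mc{K} \otimes \mc{S})_{\theta} = 0 \quad \text{for} \quad g+D < i < 2m.
\end{equation}

Let $i_0 \le D$ be least with $H^{i_0}(Q,C)_{\theta} \neq 0$. The cone of $k \to \mc{K}$ is an iterated extension of trivial modules in positive degrees, so $H^{i_0}(Q,C \otimes \mc{K})_{\theta} \neq 0$ as well. By i and Lemma \ref{sym}b, the maps
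$$
H^i(Q,C \otimes \mc{K} \otimes \tau_{\le 2j-2}\mc{S}) \to H^i(Q,C \otimes \mc{K} \otimes \tau_{\le 2j}\mc{S})
$$
are injective for all $i$. They are $\T$-linear, being induced by maps of finite complexes, though the splittings need not be. It follows that $H^i(Q,C \otimes \mc{K} \otimes \mc{S})$ has a $\T$-stable filtration with graded pieces $H^{i-2j}(Q,C \otimes \mc{K})$ for $0 \le j \le m$.

Take $i \in \{g+D+1,g+D+2\}$ with $i \equiv i_0 \bmod 2$. Then $i < 2p-2 = 2m$, and the graded piece with $j = (i-i_0)/2$ has nonzero $\theta$-part. This contradicts \eqref{vanish}.
\end{proof}

\section{Local study} \label{localstudy}

In this section, we fix an admissible prime $\fq$ of norm $q$ and take $Q = Q_{\fq}$ and $e = e_{\fq}$. We construct a complex $\mc{K}$ for which all simple modules other than the Steinberg module are negligible. Cohomology has coefficients in $k$ when none are indicated.

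\subsection{Parabolic subgroups}

\begin{notation}
Let $T \subset B \subset Q$ be the groups of points of a split maximal torus and a Borel subgroup, and let $\Delta$ be the Sylow $p$-subgroup of $T$. For a set $J$ of simple roots, let $P_J \supset B$ be the corresponding parabolic subgroup, with Weyl group $W_J$. Set $X_k = X \otimes_{\Z} k$.
\end{notation}

For $\chi \in X$, let $s_{\chi}$ and $y_{\chi}$ be the pullbacks of $s$ and $y$ by $\chi \colon \Delta \to \F_q^{\times}$. These are additive in $\chi$, and they give a $W$-equivariant isomorphism
$$
H^*(\Delta) \cong \textstyle\bigwedge X_k \otimes \Sym X_k.
$$

\begin{lemma} \label{swan}
Restriction identifies $H^*(P_J)$ with $H^*(\Delta)^{W_J}$.
\end{lemma}

\begin{proof}
We have $[Q:B] = \sum_{w \in W} q^{\ell(w)} \equiv |W| \bmod p$, so $\Delta$ is an abelian Sylow $p$-subgroup of $Q$ and of $P_J$. By a lemma of Swan \cite{swan}, the ring $H^*(P_J)$ is the ring of invariants in $H^*(\Delta)$ of the normalizer of $\Delta$ in $P_J$. No root is trivial on $\Delta$, as $p$ is odd, so the identity component of the centralizer of $\Delta$ is the maximal torus. The normalizer therefore acts through $W_J$.
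\end{proof}

The next computation parallels that of the twisted equivariant cohomology of a compact Lie group by Freed, Hopkins and Teleman \cite{fht}.

\begin{proposition} \label{koszul}
If $J$ is nonempty, then cup product with $e$ on $H^*(P_J)$ has kernel equal to its image.
\end{proposition}

\begin{proof}
The restriction of $e$ to $\Delta$ is $\sum_{\alpha \in \Phi} s_{\alpha}y_{\alpha}$. By Lemma \ref{numerics}b, this equals $\sum_{i=1}^r s_{\chi_i}y_{\psi_i}$ for two bases $(\chi_i)$ and $(\psi_i)$ of $X_k$. With cup product by $e$ as its differential, $H^*(\Delta)$ is thus the Koszul cochain complex of the regular sequence $y_{\psi_1},\ldots,y_{\psi_r}$ in $\Sym X_k$. Its cohomology is the line $\bigwedge^r X_k$, on which each reflection acts as $-1$. Taking $W_J$-invariants is exact, and $W_J$ contains a reflection.
\end{proof}

Since $p \nmid |W|$, the ring $(\Sym X_k)^W$ is a polynomial ring on homogeneous elements $x_1,\ldots,x_r$. Moreover, $\Sym X_k$ is free over it, and $\Sym X_k/(x_1,\ldots,x_r)$ vanishes in polynomial degrees greater than $N$. We view the $x_i$ as classes of even degree in $H^*(Q)$ by Lemma \ref{swan}.

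\begin{definition}
Set $\mc{K} = \mc{E}(x_1) \otimes \cdots \otimes \mc{E}(x_r)$.
\end{definition}

This is a complex of the type studied by Benson and Carlson \cite{bc}. By the K\"unneth formula, it has the properties required in Section \ref{cohstudy}.

\begin{corollary} \label{parabolic}
If $J$ is nonempty, then $H^*(P_J,\mc{K})$ vanishes in degrees greater than $g$, and cup product with $e$ on it has kernel equal to its image.
\end{corollary}

\begin{proof}
The $k[x_1,\ldots,x_r]$-module $H^*(P_J)$ is a direct summand of the free module $H^*(\Delta)$, so the $x_i$ form a regular sequence on it. Applying \eqref{gysin} for $P_J$ repeatedly, we obtain
$$
H^*(P_J,\mc{K}) \cong H^*(P_J)/(x_1,\ldots,x_r).
$$
This is a summand of $H^*(\Delta)/(x_1,\ldots,x_r)$, which vanishes above degree $r+2N = g$. The cokernel of an injective endomorphism of an exact complex is exact, so the second statement follows from Proposition \ref{koszul} by dividing by one $x_i$ at a time.
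\end{proof}

\subsection{Simple modules}

\begin{definition}
Set $\mc{I} = \Ind_B^Q k$, and for each simple root $\alpha$, let $\mc{I}_{\alpha} = \Ind_{P_{\{\alpha\}}}^Q k \subset \mc{I}$. The \emph{Steinberg module} is $\St_{\fq} = \mc{I}/\sum_{\alpha} \mc{I}_{\alpha}$. It has dimension $q^N$ by the Solomon--Tits theorem.
\end{definition}

The following lemma is well known, and we include its short proof.

\begin{lemma} \label{semisimple}
The module $\mc{I}$ is semisimple, and $\St_{\fq}$ is simple. A simple module $\sigma$ that is not a summand of $\mc{I}$ has $H^*(Q,\sigma) = 0$.
\end{lemma}

\begin{proof}
Write $B = B' \rtimes \Delta$ with $B'$ of order prime to $p$. For any simple $\sigma$, the spaces $\sigma^B$ and $\sigma_B$ are the invariants and coinvariants of the $p$-group $\Delta$ on $\sigma^{B'}$, so each is nonzero exactly when $\sigma^{B'}$ is. Thus $\sigma$ is a quotient of $\mc{I}$ if and only if it is a submodule. If it is neither, then $H^*(B,\sigma) = H^*(\Delta,\sigma^{B'}) = 0$, and $H^*(Q,\sigma) = 0$ since $p \nmid [Q:B]$.

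As $q = 1$ in $k$, the Hecke algebra $\End_Q(\mc{I})$ is the semisimple algebra $k[W]$. Every nonzero map between indecomposable summands of $\mc{I}$ is therefore an isomorphism. Any such summand has a nonzero map to another that factors through a simple module, by the previous paragraph, so it is simple.

Finally, $\St_{\fq}^B$ is the space of functions on $W$ modulo the span of those that are right-invariant under some simple reflection. This has dimension one, and every simple summand of $\St_{\fq}$ contributes to it.
\end{proof}

\begin{theorem} \label{local}
Every simple $k[Q]$-module other than $\St_{\fq}$ is negligible.
\end{theorem}

\begin{proof}
If $\sigma$ is not a summand of $\mc{I}$, then $H^*(Q,\sigma \otimes \mc{K}) = 0$ by Lemma \ref{semisimple}, since $Q$ acts trivially on $H^*(\mc{K})$. If $\sigma$ is a summand of $\mc{I}$ other than $\St_{\fq}$, then it is a summand of some $\mc{I}_{\alpha}$. By Shapiro's lemma, the $H^*(Q)$-module $H^*(Q,\sigma \otimes \mc{K})$ is then a summand of $H^*(P_{\{\alpha\}},\mc{K})$, and we apply Corollary \ref{parabolic}.
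\end{proof}

\begin{remark}
The complex $\mc{K}$ has nonzero, finite-dimensional $Q$-cohomology, yet $Q$ acts trivially on $H^*(\mc{K})$. Finiteness of the cohomology of $Y_K$ is thus not enough by itself to produce a Steinberg constituent.
\end{remark}

\section{Global study}

In this section, we relate the classes $e_{\fq}$ for different primes, prove the main theorem, and draw its consequences.

\subsection{Reciprocity}

For $h \in G(\Af)$ and $\fq \notin S$, we have the homomorphism $\Gamma_h \to K \to Q_{\fq}$ of Remark \ref{shapiro}. We use it to pull $e_{\fq}$ back to $\Gamma_h$.

\begin{lemma} \label{reciprocity}
Let $\fq_1,\ldots,\fq_n \notin S$ have norms congruent to $\pm 1$ modulo $p$. If $\sum_i a_i\lambda_{\fq_i} = 0$ with $a_i \in \F_p$, then $\sum_i a_ie_{\fq_i} = 0$ in $H^3(\Gamma_h,\F_p)$ for all $h$.
\end{lemma}

\begin{proof}
For each prime $v$, choose a $K_v$-stable lattice $\mf{L}_v$ in $\Lie G \otimes_F F_v$, taking $\mf{L}_v = \Lie \mc{G}_v$ for $v \notin S$. Let $\mf{L}$ be the $\OO$-lattice in $\Lie G$ with completions $\Ad(h_v)\mf{L}_v$. It is stable under $\Gamma_h$, and its direct sum with a suitable fractional ideal is free. Letting $\Gamma_h$ act trivially on that ideal, we obtain $\rho \colon \Gamma_h \to \SL_{g+1}(\OO)$. For each $i$, the reduction of $\rho$ modulo $\fq_i$ is conjugate in $\GL_{g+1}(\F_{\fq_i})$ to the sum of the trivial character and the adjoint representation of $Q_{\fq_i}$. Hence $e_{\fq_i} = \rho^*\lambda_{\fq_i}$ on $\Gamma_h$, with the same $\rho$ for every $i$.
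\end{proof}

\subsection{Steinberg constituents}

\begin{theorem} \label{main}
Let $\theta$ be an eigensystem, and let $\fq$ be admissible. Suppose that there is a set $R$, possibly empty, of at most $r_2$ primes that are $\theta$-regular and different from $\fq$, such that $\lambda_{\fq}$ lies in the span of the $\lambda_{\fl}$ with $\fl \in R$. Then $\St_{\fq}$ is a constituent of $H^*(Y_{K(\fq)},L)_{\theta}$.
\end{theorem}

\begin{proof}
Let $K_1 \subset K_0 \subset K$ be obtained by replacing $K_{\fl}$, for each $\fl \in R$, by the groups $I_1 \subset I$ of Section \ref{iwahori}. Let $K_0(\fq)$ and $K_1(\fq)$ be their intersections with $K(\fq)$. Set $\Delta_R = K_0/K_1 = \prod_{\fl \in R} \Delta_{\fl}$. Choose a surjection $\Lambda \to \Delta_R$ from a free abelian group of rank $r|R|$, and let $\Lambda_0$ be its kernel.

Set $Q = Q_{\fq}$, and let $C$ be the complex of inhomogeneous cochains of $G(F) \times \Lambda$ with values in $\mc{A}(K_1(\fq),L)$, on which $\Lambda$ acts through $\Delta_R$. It computes the cohomology of a torus bundle over $Y_{K_0(\fq)}$. Let $\T$ be the monoid algebra over $\T_{S \cup R \cup \{\fq\}}$ on the operators $U_{\fl,\nu}$ for $\fl \in R$ and dominant $\nu$. By Remark \ref{iwfacts}b, $C$ is a complex of $\T[Q]$-modules. Choose a Satake parameter $\chi_{\fl}$ for each $\fl \in R$, and extend $\theta$ to a character $\theta'$ of $\T$ by $\theta'(U_{\fl,\nu}) = \chi_{\fl}(\nu)$. Applying Lemma \ref{regular} at each prime of $R$ gives isomorphisms
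\begin{equation} \label{levelchange}
H^i(Y_{K_0},L)_{\theta'} \cong H^i(Y_K,L)_{\theta} \quad \text{and} \quad
H^i(Y_{K_0(\fq)},L)_{\theta'} \cong H^i(Y_{K(\fq)},L)_{\theta},
\end{equation}
the second of $k[Q]$-modules. We verify the hypotheses of Theorem \ref{criterion} for $C$ and $\theta'$.

The group $\Lambda_0$ is central and acts trivially on $\mc{A}(K_1(\fq),L)$, which is coinduced as a $\Delta_R$-module. The Hochschild--Serre spectral sequence for $\Lambda_0$ therefore has the form
\begin{equation} \label{hs}
E_2^{a,b} = H^a(Y_{K_0(\fq)},L) \otimes \textstyle\bigwedge^b \Hom(\Lambda_0,k) \Rightarrow H^{a+b}(C).
\end{equation}
It is $\T[Q]$-linear, with $\T[Q]$ acting on the first factor. Thus $H^*(C)$ is finite-dimensional and vanishes above $D = d+rr_2$, and $g+D+4 < 2p$ by Lemma \ref{numerics}c.

The module $\mc{A}(K_1(\fq),L)$ is also coinduced for $Q$, so for any finite complex $A$, we have
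\begin{equation} \label{descent}
H^*(Q,C \otimes A) \cong H^*(G(F) \times \Lambda,\mc{A}(K_1,L \otimes A)).
\end{equation}
For $A = k$, the right-hand side is the abutment of the analogue of \eqref{hs} with $K_0$ in place of $K_0(\fq)$. In its $\theta'$-part, the nonzero term of least total degree survives. By \eqref{levelchange}, there is such a term, and its degree is at most $d$. This is condition ii.

The orbits of $G(F) \times \Lambda$ on $G(\Af)/K_1$ correspond to the finitely many elements of $G(F) \backslash G(\Af)/K_0$. The stabilizer of $hK_1$ is the fiber product
$$
\tilde{\Gamma}_h = (G(F) \cap hK_0h^{-1}) \times_{\Delta_R} \Lambda,
$$
and Shapiro's lemma identifies \eqref{descent} with $\bigoplus_h H^*(\tilde{\Gamma}_h,L \otimes A)$, naturally in $A$. For $\fl \in R$, the map $\tilde{\Gamma}_h \to Q_{\fl}$ lands in a Borel subgroup, on which $e_{\fl}$ is the inflation of $\sum_{\alpha} s_{\alpha}y_{\alpha} \in H^3(\Delta_{\fl},\F_p)$. The map $\tilde{\Gamma}_h \to \Delta_{\fl}$ factors through $\Lambda$. Each $y_{\alpha}$ is the class of an abelian extension, so it pulls back to zero on the free abelian group $\Lambda$. Thus $e_{\fl}$ vanishes on $\tilde{\Gamma}_h$ for all $\fl \in R$. By Lemma \ref{reciprocity}, so does $e_{\fq}$. This is condition i.

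Theorems \ref{criterion} and \ref{local} now show that $\St_{\fq}$ is a constituent of $H^*(C)_{\theta'}$. By \eqref{hs} and \eqref{levelchange}, it is a constituent of $H^*(Y_{K(\fq)},L)_{\theta}$.
\end{proof}

\begin{definition}
An eigensystem $\theta$ is \emph{nondegenerate} if, for every finite set $S'$ of primes, the forms $\lambda_{\fl}$ for $\theta$-regular $\fl \notin S'$ span $V^*$.
\end{definition}

\begin{corollary} \label{maincor}
Let $\theta$ be an eigensystem, and let $\fq_1,\ldots,\fq_n$ be distinct admissible primes with product $\mf{n}$. Suppose that
\begin{enumerate}
\item[a.] $\lambda_{\fq_i} = 0$ for all $i$, or
\item[b.] $p \nmid |K_2(\OO)|$ and $\theta$ is nondegenerate.
\end{enumerate}
Set $K(\mf{n}) = \bigcap_i K(\fq_i)$. Then $\St_{\fq_1} \boxtimes \cdots \boxtimes \St_{\fq_n}$ is a constituent of $H^*(Y_{K(\mf{n})},L)_{\theta}$. In particular,
$$
\dim H^*(Y_{K(\mf{n})},L)_{\theta} \ge (\Nm\mf{n})^N.
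$$
\end{corollary}

\begin{proof}
For $n = 1$, apply Theorem \ref{main}. In case a, take $R$ empty. In case b, choose $R$ so that the $\lambda_{\fl}$ form a basis of $V^*$, which has dimension $r_2$ by Theorem \ref{Kthree}.

In general, let $\mc{P}_i$ be the projective cover of $\St_{\fq_i}$, and let $\mc{P}$ be the external tensor product of the $\mc{P}_i$. Then
$$
H^*(Y_K,L \otimes \mc{P}^*) \cong \Hom_{K/K(\mf{n})}(\mc{P},H^*(Y_{K(\mf{n})},L)),
$$
so the assertion is that $\theta$ remains an eigensystem when $L$ is replaced by $L \otimes \mc{P}^*$ and the $\fq_i$ are added to $S$. This follows from the case $n = 1$ by adding one prime at a time, since enlarging $S$ preserves nondegeneracy.
\end{proof}

\begin{remark}
Let $\fq$ be as in Theorem \ref{main}, and let $\Pi$ be the direct limit of the $\theta$-parts of cohomology over all levels at $\fq$. Taking invariants under the kernel of $K_{\fq} \to Q_{\fq}$ is exact. Hence some irreducible subquotient $\Pi'$ of the $G(F_{\fq})$-representation $\Pi$ has $\St_{\fq}$ as a constituent of these invariants, and $\mf{Z}_{\fq}$ acts on $\Pi'$ through $\theta$. For $G(F_{\fq}) = \PGL_n(F_{\fq})$, the action of $\mf{Z}_{\fq}$ determines the supercuspidal support \cite{helm}. So $\Pi'$ is a constituent of the unramified principal series attached to $\theta$, as one expects of level raising.
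\end{remark}

\subsection{Nondegenerate and Eisenstein systems}

We first give sufficient conditions for case b of Corollary \ref{maincor}.

\begin{lemma} \label{nondegcrit}
An eigensystem $\theta$ is nondegenerate in each of the following cases, where in b and c we suppose that $G$ is an inner form of a split group, with dual group $\hat{G}$.
\begin{enumerate}
\item[a.] The field $F$ is totally real and $p \nmid |K_2(\OO)|$.
\item[b.] The $\theta$-regular primes have upper density greater than $1/p$ among the admissible primes.
\item[c.] There is a continuous homomorphism $\bar{\rho} \colon \Gal(\overline{F}/F(\mu_p)) \to \hat{G}(k)$ such that, over almost every admissible $\fl$, the semisimple parts of Frobenius elements are conjugate to the Satake parameter of $\theta$. Moreover, the image of $\bar{\rho}$ has no quotient of order $p$, and it contains a conjugate of an element of $\Hom(X_*,k^{\times})$ with trivial stabilizer in $W$.
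\end{enumerate}
\end{lemma}

\begin{proof}
In case a, we have $V = 0$. In the other cases, a prime outside $S$ is admissible exactly when it splits completely in $F(\mu_p)$. Given a nonzero $v \in V$, we must find infinitely many $\theta$-regular $\fl$ with $\lambda_{\fl}(v) \neq 0$. By Remark \ref{chebotarev}, the admissible $\fl$ with $\lambda_{\fl}(v) = 0$ have relative density $1/p$, which settles b. In case c, the field cut out by $\bar{\rho}$ is linearly disjoint from $F^{(v)}$ over $F(\mu_p)$. There are then infinitely many degree one primes of $F(\mu_p)$ that are inert in $F^{(v)}$ and whose Frobenius elements map to the given conjugacy class.
\end{proof}

For $\GL_n$ over a totally real or CM field, representations with the required Frobenius elements are provided by Scholze \cite{scholze}.

Case a of Corollary \ref{maincor} requires nothing of $\theta$. In particular, it applies to the Eisenstein system $\theta_0$ by which $\T_S$ acts on the constant functions in $H^0(Y_K,k)$. Here the condition on $\fq$ has a Galois-theoretic meaning.

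\begin{lemma} \label{poitoutate}
Let $\fq \notin S$ satisfy $\Nm\fq \equiv \pm 1 \bmod p$. Then $\lambda_{\fq} = 0$ if and only if there is an extension
\begin{equation} \label{extension}
0 \to \Z/p \to M \to \mu_p \to 0
\end{equation}
of $\Gal(\overline{F}/F)$-modules that is split at the primes over $p$, unramified outside $p\fq$, and ramified at $\fq$.
\end{lemma}

\begin{proof}
Such an $M$ is killed by $p$, being split at the primes over $p$, so it corresponds to a class in $H^1(F,\mu_p^{\otimes -1})$. Consider the classes that are trivial over $p$ and unramified outside $p\fq$. By Poitou--Tate duality \cite[Theorem 1.7.3]{rubin}, their image in $H^1(F_{\fq},\mu_p^{\otimes -1})/H^1(\F_{\fq},\mu_p^{\otimes -1})$ is the annihilator of the image of $H^1(\OO[\frac{1}{p}],\mu_p^{\otimes 2})$ in the dual group $H^1(\F_{\fq},\mu_p^{\otimes 2})$. The latter group has order $p$, and the lemma follows from Theorem \ref{Kthree}.
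\end{proof}

\begin{corollary} \label{eiscor}
Let $\fq$ be admissible. If there is an extension \eqref{extension} as in Lemma \ref{poitoutate}, then $\St_{\fq}$ is a constituent of $H^*(Y_{K(\fq)},k)_{\theta_0}$.
\end{corollary}

This is of most interest for anisotropic $G$, where there are no Eisenstein series. For $F = \Q$, the extension exists for every prime congruent to $1$ modulo $p$, in agreement with Mazur's criterion \cite{mazur} for an Eisenstein congruence at prime level.

\section{The rank one case}

Classical level raising often takes place at primes of norm $-1$ modulo $p$. In this last section, we treat these primes when $G$ is a form of $\SL_2$ or $\PGL_2$, still over an arbitrary number field.

Let $\fq \notin S$ have norm $q \equiv -1 \bmod p$. Then $Q = Q_{\fq}$ is $\SL_2(\F_q)$ or $\PGL_2(\F_q)$. A Sylow $p$-subgroup $\Delta$ is cyclic and lies in a nonsplit torus, and its normalizer acts on it by inversion. The principal block therefore has two simple modules \cite{dade}. They are $k$ and the cuspidal constituent $\sigma_{\fq}$, of dimension $q-1$, of the Steinberg module \cite{burkhardt}.

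\begin{theorem}
Let $\theta$ be an eigensystem. Suppose that $\lambda_{\fq} = 0$, or that $p \nmid |K_2(\OO)|$ and $\theta$ is nondegenerate. Then $\sigma_{\fq}$ is a constituent of $H^*(Y_{K(\fq)},L)_{\theta}$.
\end{theorem}

\begin{proof}
By \cite{swan}, we have $H^*(Q,k) = k[y^2] \otimes \bigwedge[sy]$ inside $H^*(\Delta,k)$. As a $\Delta$-module, the adjoint representation is $\F_q \oplus \F_{q^2}$, with $\Delta$ acting on the second summand through an isomorphism onto the Sylow $p$-subgroup of $\F_{q^2}^{\times}$. By the definition of $\epsilon_{\fq}$, the class $e = e_{\fq}$ is then a nonzero multiple of $sy$.

Take $\mc{K} = \mc{E}(y^2)$. By \eqref{gysin}, we have $H^*(Q,\mc{K}) = k \oplus ke$. Since $g = 3$, the trivial module is negligible. So is each simple module outside the principal block, as it has no cohomology. Thus $\sigma_{\fq}$ is the only simple module that can fail to be negligible.

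Choose $R$ as in the proof of Corollary \ref{maincor}. The proof of Theorem \ref{main} uses the admissibility of $\fq$ only through Theorem \ref{local}, and we have just supplied a replacement for that result.
\end{proof}

\end{document}
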